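# Derived contraction algebras classify threefold flips and flops

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Booth's derived contraction algebra to all flipping and flopping contractions of terminal threefolds, by carrying out his construction on the canonical covering stack. We prove that it recovers the complete local base. When the threefold is not Gorenstein, as is always the case for a flip, it recovers the whole contraction. The bases in question are not hypersurfaces, so the Mather–Yau theorem is unavailable. Instead we show that a quasi-isomorphism of derived contraction algebras can be modified so as to commute with duality, and that it then comes from an isomorphism of threefolds.

## 1. Introduction

The small contractions in the threefold minimal model program are the **flipping** and **flopping** contractions of terminal threefolds. Donovan and Wemyss [DW] conjectured that the base of a smooth flop is determined by a finite-dimensional algebra, its contraction algebra. Booth enhanced this invariant to a dga, the **derived contraction algebra**, and proved that it determines the base of an isolated crepant contraction of a rational curve in a smooth variety [B1, Theorem A]; see also Hua and Keller [HK]. He later allowed Gorenstein terminal singularities [B2]. The original conjecture is now a theorem [JKM], and underlies the classification of smooth flops [BW]. For a recent survey, see [W].

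These results concern Gorenstein flops. There the base is a hypersurface, and one recovers it from its Tjurina algebra, which is the zeroth Hochschild cohomology of the singularity category. A flipping curve, on the other hand, always passes through a non-Gorenstein point, and the base of a flip is not even $\mathbb Q$-Gorenstein. In this paper we treat all flips and flops.

### 1.1. The derived Donovan–Wemyss conjecture for flips and flops

Following Kawamata [Ka] and Abramovich–Chen [AC], we replace a terminal threefold $X$ by its canonical covering stack $\mathcal X$. Van den Bergh's construction [VdB] gives a noncommutative model $A$ for $\mathcal X$, and the derived contraction algebra is the derived quotient $Q=A/^{\mathbb L}AeA$ (2.2.3). If $X$ is Gorenstein then $\mathcal X=X$, and this is Booth's definition.

**Theorem A.** *Let $X\to\operatorname{Spec}R$ and $X'\to\operatorname{Spec}R'$ be small contractions of terminal threefolds, with complete local bases and relatively nef anticanonical divisors. If their derived contraction algebras are quasi-isomorphic, then $R\cong R'$. If moreover $X$ is not Gorenstein, then the two contractions are isomorphic. In particular, the derived contraction algebra determines every terminal threefold flip.*

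There is no restriction on the indices, on the types of singularity, or on the number of curves. The Gorenstein case follows from [B2], and our contribution is the non-Gorenstein case. The nefness hypothesis cannot be dropped, even when $X$ is smooth (5.2.1).

### 1.2. Self-duality

A quasi-isomorphism $Q'\simeq Q$ induces an equivalence $\Phi$ between the relative singularity categories $D^b(\mathcal X')/\langle\mathcal O\rangle$ and $D^b(\mathcal X)/\langle\mathcal O\rangle$. We call such equivalences **t-exact**. Both categories carry the duality $\mathbb R\mathcal Hom(-,\mathcal O)$, and we call $\Phi$ **self-dual** if it commutes with this duality up to isomorphism. Let $C$ and $C'$ be the exceptional curves, and suppose that $X$ is not Gorenstein.

**Theorem B.** *A self-dual t-exact equivalence lifts to an equivalence $D^b_{C'}(\mathcal X')\to D^b_C(\mathcal X)$, which acts on sheaves as pushforward along an isomorphism $\mathcal X'\to\mathcal X$.*

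**Theorem C.** *Every t-exact equivalence becomes self-dual after composition with a suitable t-exact autoequivalence.*

The obstructions to lifting $\Phi$ take values in $\omega^{-1}\otimes\operatorname{Tor}_1^R(k,k)$. On a threefold such classes behave like bivector fields, so duality changes their sign. They therefore vanish when $\Phi$ is self-dual. Theorem C is proved by taking a square root in a pro-algebraic group.

Our use of Serre duality to find points is modelled on Bondal and Orlov [BO]. The strategy of extending an equivalence from a semiorthogonal component appears, for Enriques surfaces, in [LNSZ].

### 1.3. Notation and conventions

We work over an algebraically closed field $k$ of characteristic zero. Derived categories are taken with their dg enhancements, and functors between them are $k$-linear dg functors. Limits and colimits of categories and spaces are homotopy limits and colimits. We write $\mathcal C(F,G)$ for a mapping complex, $(-)^*$ for the $k$-linear dual, and $C_2$ for the group of order two. If $\omega$ is a line bundle, we abbreviate $\omega\otimes F$ to $\omega F$. A sheaf on a curve is **pure** if it has no nonzero subsheaf of finite length. Objects attached to $X'$ carry a prime.

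### 1.4. Structure of the paper

Section 2 defines the derived contraction algebra. In Section 3 we recover from it the relative singularity category and the non-Gorenstein points. Section 4 proves Theorem B, and Section 5 proves Theorems C and A.

## 2. The derived contraction algebra of a flip or flop

### 2.1. General setup

**Setup 2.1.1.** The morphism $f:X\to\operatorname{Spec}R$ is obtained from a small projective birational morphism of normal threefolds by completing the base at a closed point $\mathfrak m$. The reduced closed fibre is a curve $C=\bigcup C_j$, the threefold $X$ is terminal, and $-K_X$ is $f$-nef.

Let $\rho:\mathcal X\to X$ be the canonical covering stack, whose charts are the index one covers. Put $\pi=f\rho$, let $\omega$ be the canonical line bundle of $\mathcal X$, and let $\mathcal C_j$ be the reduced substack over $C_j$. Call a point **stacky** if $X$ is not Gorenstein there, and call $C_j$ stacky if it contains such a point. We use the following standard facts.

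- **(T1)** The singularities of $\mathcal X$ are isolated hypersurface singularities. At a point of index $r$, the stack is formally $[\operatorname{Spec}\tilde{\mathcal O}/\mu_r]$. The action is free off the closed point, and the character of $\omega$ is faithful [Re].
- **(T2)** If $r\ge3$, the tangent space $T$ of $\tilde{\mathcal O}$ contains two distinct faithful characters. If $r=2$, it consists of three sign characters and at most one trivial character [M1, Re].
- **(T3)** One has $\mathbb R\Gamma(\mathcal O)=R$ and $H^1(\omega)=H^1(\omega^{-1})=0$, by Kawamata–Viehweg vanishing. In particular $C$ is connected and $C_j\cong\mathbb P^1$.
- **(T4)** One has $K_X\cdot C_j>-1$ [Be, M2]. So $\omega$ has degree zero on non-stacky components, and by (T3) it is trivial on every thickening of a union of them.

The fibres have dimension at most one, so $H^2$ vanishes and $H^1$ is right exact. Since $f$ is small, $R$ is singular, so $k$ is not a perfect $R$-module.

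For a closed point $x$, let $k_x$ be the structure sheaf of its residual gerbe. At a stacky point $p$ of index $r$, put $k_{p,i}=\omega^ik_p$ for $i\in\mathbb Z/r$. Let $S_j$ be the pullback of $\mathcal O_{C_j}(-1)$ to $\mathcal C_j$.

### 2.2. The construction

Call a complex $F$ on $\mathcal X$ **acyclic** if $\mathbb R\Gamma(F)=0$. This holds exactly when all its cohomology sheaves are acyclic. Let $\mathcal N$ be the category of acyclic quasi-coherent complexes, $\mathcal N^b$ its bounded coherent part, and $\mathcal A$ the abelian category of acyclic coherent sheaves. All of these are supported on $C$.

If $C_j$ is stacky, then $\omega|_{\mathcal C_j}\in\mathcal A$. Indeed $H^1$ vanishes by (T3), and a nonzero section would vanish at a stacky point and force $K_X\cdot C_j>0$.

**Lemma 2.2.1.** *Every object of $\mathcal A$ has finite length. The simple objects are the $S_j$ and the $k_{p,i}$ with $i\ne0$.*

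*Proof.* The sheaf $S_j$ is the largest pure quotient of $\rho^*\mathcal O_{C_j}(-1)$. It has no quotient $k_{p,i}$ with $i\neq0$, so it is simple in $\mathcal A$.

Let $0\ne F\in\mathcal A$. If $F$ is not pure, it contains some $k_{p,i}$ with $i\ne0$. If $F$ is pure, the acyclic sheaf $\rho_*F$ contains some $\mathcal O_{C_j}(-1)$ [VdB, §3.5], and by adjunction $F$ contains $S_j$. Now use noetherian induction. ∎

**Lemma 2.2.2.** *There is a unique basic tilting bundle $\mathcal T$ on $\mathcal X$ such that $H^1(\mathcal T)=0$, and $\operatorname{Ext}^1(\mathcal T,F)=0$ for every coherent $F$ with $H^1(F)=0$. It has $\mathcal O$ as a summand.*

*Proof.* We follow [VdB]. Let $\mathcal L$ be pulled back from an ample line bundle on $X$. Choose a generator $\mathcal V$ of the derived category which is a finite sum of bundles $\mathcal L^{-a}\omega^i$ with $a\gg0$. Then $\operatorname{Ext}^1(\mathcal V,-)$ vanishes on $\mathcal O$ and, by 2.2.1, on $\mathcal A$. If $H^1(F)=0$, the cokernel of $H^0(F)\otimes_R\mathcal O\to F$ is acyclic. Hence $\operatorname{Ext}^1(\mathcal V,F)=0$.

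Generators of $H^1(\mathcal V)$ define an extension $0\to\mathcal V\to\mathcal M\to\mathcal O^m\to0$ with $H^1(\mathcal M)=0$. Let $\mathcal T$ be the basic part of $\mathcal O\oplus\mathcal M$. Two bundles as in the statement have no higher Ext groups in either direction, so they have the same summands. ∎

**Definition 2.2.3.** Put $A=\operatorname{End}(\mathcal T)$ and $e=\mathrm{id}_{\mathcal O}$. The **derived contraction algebra** is the derived quotient $Q=A/^{\mathbb L}AeA$ of Braun–Chuang–Lazarev [BCL].

Since $\pi$ is an isomorphism in codimension one, we have $A=\operatorname{End}_R(Ae)$. Each $H^j(Q)$ is a finitely generated $R$-module supported at $\mathfrak m$, and so is finite-dimensional. Tilting identifies $\mathcal N$ with $D(Q)$, the category $\mathcal N^b$ with $D_{\rm fd}(Q)$, and $\mathcal A$ with $\mathbf{mod}\text{-}H^0(Q)$.

## 3. The relative singularity category

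### 3.1. Recovery from the derived contraction algebra

Put $\mathcal D=D^b(\operatorname{coh}\mathcal X)$, and let $\mathcal D_C$ and $\mathcal D_p$ be the subcategories supported on $C$ and at $p$. The kernel of $\mathcal O_{\mathcal C_j}\to k_x$ is acyclic for every $x\in C_j$. Hence $\mathcal D_C$ is generated by $\mathcal N^b$ and any one $k_x$.

Let $\mathcal E$ be the idempotent completion of $\mathcal D/\langle\mathcal O\rangle$; compare [KY]. Mapping complexes in this quotient are computed by the triangle
$$\mathsf I(F,G)\to\mathcal D(F,G)\to\mathcal E(F,G)\xrightarrow{\ \partial\ },\qquad \mathsf I(F,G)=\mathbb R\Gamma(G)\otimes^{\mathbb L}_R\mathbb R\Gamma(F^\vee),\tag{3.1}$$
where $F^\vee=\mathbb R\mathcal Hom(F,\mathcal O)$. The duality $(-)^\vee$ descends to $\mathcal E$.

Put $\mathbb DF=\omega F^\vee$. For $F\in\mathcal D_C$, Serre duality gives $\mathbb R\Gamma(F^\vee)=\mathbb R\Gamma(\omega F)^*[-3]$. Therefore $\mathbb D$ preserves $\mathcal N^b$, and
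$$\mathcal D(F,G)=\mathcal E(F,G)\quad\text{if }G\in\mathcal N^b\text{ or }F\in\omega^{-1}\mathcal N^b.\tag{3.2}$$
So $\mathcal N^b$ and $\omega^{-1}\mathcal N^b$ are full subcategories of $\mathcal E$, exchanged by duality.

Let $\mathcal P\subset\mathcal E$ be the thick subcategory generated by perfect complexes. The functor
$$y:\mathcal E\to\mathcal N,\qquad F\mapsto\operatorname{cone}(\mathbb L\pi^*\mathbb R\pi_*F\to F)$$
identifies $\mathcal P$ with $\mathbf{per}\,Q$. It satisfies $\mathcal E(P,F)=\mathcal N(yP,yF)$ for $P\in\mathcal P$.

**Proposition 3.1.1.**

*i) An object $F\in\mathcal E$ lies in $\mathcal N^b$ if and only if $\mathcal E(P,F)$ has finite-dimensional total cohomology for all $P\in\mathcal P$.*

*ii) Put $\mathcal N^0=\mathcal N^b\cap\mathbf{per}\,Q$. Then $\mathcal E$ is the pushout of $\mathcal N^b\leftarrow\mathcal N^0\to\mathbf{per}\,Q$ among idempotent complete pretriangulated categories.*

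*Proof.* For i), the condition says that $yF\in\mathcal N^b$. Replacing $F$ by $F\oplus F[1]$, we may assume that it comes from $\mathcal D$. If $yF$ is bounded, so is $\mathbb L\pi^*\mathbb R\pi_*F$. Its derived fibre at a smooth point of $C$ is then bounded, so $\mathbb R\pi_*F$ is perfect. Thus $F\cong yF$ in $\mathcal E$.

For ii), let $N\in\mathcal N^b$. In high degrees, $\operatorname{Ext}^i(N,N)$ is the sum of the stable Ext groups at the singular points of $\mathcal X$. By (T1) the stable categories there are periodic. So there is a map
$$t:N\to N[m],\qquad m>0,\tag{3.3}$$
whose cone is perfect on $\mathcal X$. The cones of all powers of $t$ lie in $\mathcal N^0$.

For $P\in\mathcal P$, the complexes $\mathcal E(P,N)$ and $\mathcal E(N,P)$ are bounded above, by (3.1) and because $\mathcal X$ is Gorenstein. Any map between $P$ and $N$, in either direction, is therefore killed by a power of $t$, and factors through $\mathcal N^0$.

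The rest is a Mayer–Vietoris argument, as in [Ri]. The factorisation property shows that an object of $\operatorname{Ind}\mathcal P$ which is right orthogonal to $\mathcal N^0$ is right orthogonal to $\mathcal N^b$. The same holds with $\mathcal P$ and $\mathcal N^b$ exchanged. It follows that the left adjoint of the restriction functor
$$\operatorname{Ind}\mathcal E\to\operatorname{Ind}\mathcal N^b\times_{\operatorname{Ind}\mathcal N^0}\operatorname{Ind}\mathcal P,$$
which sends a triple to its pushout, has invertible unit.

The complement of $C$ is regular, so $\mathcal D$ is generated by $\mathcal D_C$ and perfect complexes. Since $k_x$ is perfect for general $x\in C$, the categories $\mathcal N^b$ and $\mathcal P$ generate $\mathcal E$. Hence the restriction functor is conservative, and so is an equivalence. ∎

The diagram in ii) is functorially attached to $\mathcal P$. So the space of equivalences $\mathcal E'\to\mathcal E$ carrying $\mathcal P'$ onto $\mathcal P$ is the space of equivalences $\mathbf{per}\,Q'\to\mathbf{per}\,Q$. Such an equivalence is **t-exact** if it carries $\mathcal A'$ onto $\mathcal A$, or equivalently if it is induced by a quasi-isomorphism $Q'\simeq Q$. Fix a t-exact equivalence $\Phi$.

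### 3.2. The stacky points

**Lemma 3.2.1.** *There is a natural isomorphism $\Phi(\omega'^{-1}N)\cong\omega^{-1}\Phi(N)$ for $N\in\mathcal N'^b$.*

*Proof.* Dualising 3.1.1 i) shows that $\Phi$ carries $\omega'^{-1}\mathcal N'^b$ onto $\omega^{-1}\mathcal N^b$. Dualising the full faithfulness of $y$ on $\mathcal N^b$ shows that $F\mapsto\mathcal E(F,-)|_{\mathcal P}$ is fully faithful on $\omega^{-1}\mathcal N^b$. The claim now follows from Serre duality, which gives
$$\mathcal E(\omega^{-1}N,P)=\mathcal E(P,N)^*[-3].\qquad∎$$

**Proposition 3.2.2.** *There is an index-preserving bijection $p'\leftrightarrow p$ of stacky points such that $\Phi k_{p',i}\cong k_{p,i}$ for every $i$, including $i=0$. After renumbering, $\Phi S'_j\cong S_j$, and $C'_j$ is stacky if and only if $C_j$ is.*

*Proof.* We distinguish the simples $N\in\mathcal A$ by the behaviour of $\omega^{-1}N$ in $\mathcal E$.

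- If $N=S_j$ with $C_j$ non-stacky, then $\omega^{-1}N\cong N$.
- If $N=k_{p,i}$ with $i\ne0,1$, then $\omega^{-1}N$ is a different simple.
- If $N=k_{p,1}$, then $\omega^{-1}N=k_p$ has no nonzero map to a simple.
- If $N=S_j$ and $p\in C_j$ is stacky, there is a nonzero map $\omega^{-1}N\to k_{p,-1}$, but $\omega^{-1}N$ is not isomorphic to a simple.

To see the last assertion, note that otherwise this map would be invertible. Then $k_p=k_{p,-1}^\vee[3]$ would lie in $\mathcal N^b\subset\mathcal E$, and $k$ would be a perfect $R$-module.

By 3.2.1, $\Phi$ preserves these four classes, and it matches the chains $k_{p,r-1},\dots,k_{p,1}$ of successive twists. One further twist gives $\Phi k_{p'}\cong k_p$. ∎

In particular, $X$ is Gorenstein if and only if $X'$ is. Moreover $\Phi$ preserves purity and generic lengths of acyclic sheaves.

**Lemma 3.2.3.** *Let $x'\in C'_j$, let $\mathcal I'=\ker(\mathcal O_{\mathcal C'_j}\to k_{x'})$, and suppose that $\Phi k_{x'}\cong k_x$. Use (3.2) to transport the extension class, obtaining $0\to\Phi\mathcal I'\to F\to k_x\to0$. Then $F\cong\mathcal O_{\mathcal C_j}$. In particular $\Phi\mathcal O_{\mathcal C'_j}\cong\mathcal O_{\mathcal C_j}$.*

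*Proof.* By (3.2), $F$ has no nonzero map to an acyclic sheaf, since $\mathcal O_{\mathcal C'_j}$ has none. Also $\mathbb R\Gamma(F)=k$. The cokernel of $\mathcal O\to F$ is acyclic, and hence zero.

So $F$ is the structure sheaf of a substack which agrees generically with $\mathcal C_j$. Its finite length subsheaves have no sections, so they lie in the pure sheaf $\Phi\mathcal I'$ and vanish. ∎

### 3.3. Duality

Put $\Phi^\dagger(F)=\Phi(F^\vee)^\vee$, so that $\Phi$ is self-dual when $\Phi^\dagger\cong\Phi$. By 3.2.1, we have $\Phi^\dagger=\mathbb D\Phi\mathbb D'$ on $\mathcal N'^b$.

We have $\mathbb Dk_{p,i}=k_{p,-i}[-3]$. Put $S_j^\sharp=\mathbb DS_j[2]$. By duality, this is the unique pure acyclic sheaf supported on $C_j$, of generic length one, with $\operatorname{Ext}^1(k_{p,i},S_j^\sharp)=0$ for all $p$ and all $i\ne0$. Hence $\Phi S_j'^\sharp\cong S_j^\sharp$. It follows that $\Phi^\dagger$ is t-exact and agrees with $\Phi$ on simples.

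Fix a stacky point $p$ and write $k_i=k_{p,i}$. Call a pair $(i,j)$ **ordinary** if it is not $(-1,0)$. For ordinary pairs, (3.2) gives $\mathcal E(k_i,k_j)=\mathcal D(k_i,k_j)$.

**Lemma 3.3.1.** *There are isomorphisms $s_i:\Phi k'_i\to\Phi^\dagger k'_i$ which are natural with respect to $\operatorname{Ext}^1(k'_i,k'_j)$ for all ordinary pairs, and such that the transpose of $s_i$ is $s_{-1-i}$.*

*Proof.* Take indices in $\{0,\dots,r-1\}$. Twisting identifies $\operatorname{Ext}^1(k_i,k_j)$ with $V_{j-i}=\operatorname{Ext}^1(k_p,\omega^{j-i}k_p)$. Choose an isomorphism $\phi_{r-1}:\Phi k'_{r-1}\to k_{r-1}$, and obtain $\phi_{r-2},\dots,\phi_0$ from it using 3.2.1. By naturality, $\Phi$ then acts on ordinary pairs through maps $V'_{j-i}\to V_{j-i}$ which depend only on the integer $j-i$.

A trivialisation of $\omega^r$ at $p$ gives $k_i^\vee[3]\cong k_{r-1-i}$, and similarly at $p'$. Duality takes $(i,j)$ to $(r-1-j,r-1-i)$, which has the same difference. It acts on $V_{j-i}$ by a universal sign, because the length two module defined by a tangent vector is its own Matlis dual.

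Let $\psi_i:\Phi^\dagger k'_i\to k_i$ be the inverse of the dual of $\phi_{r-1-i}$. With respect to the $\psi_i$, the functor $\Phi^\dagger$ acts through the same maps $V'_{j-i}\to V_{j-i}$. Put $s_i=\psi_i^{-1}\phi_i$. ∎

## 4. Lifting self-dual equivalences

Throughout this section $X$ is not Gorenstein and $\Phi$ is self-dual. We lift $\Phi$ near the stacky points, then over the closed fibre, and finally over its thickenings.

### 4.1. Spaces of lifts

**Lemma 4.1.1.** *The equivalence $\Phi$ underlies a homotopy fixed point for the $C_2$-action $\dagger$.*

*Proof.* The component of $\Phi$ in the space of equivalences has fundamental group $HH^0(Q)^\times$, and its higher homotopy groups are vector spaces. The commutative algebra $HH^0(Q)=\varprojlim HH^0(Q,\tau_{\ge-n}Q)$ is a limit of finite-dimensional algebras.

It has no nontrivial idempotents, because all the simples are linked by nonzero Ext groups. Indeed, if $b$ is a faithful character in $T$, then $k_b,k_{2b},\dots,k_{(r-1)b}$ are linked. If $p\in C_j$, the indecomposable sheaf $\omega|_{\mathcal C_j}$ links $S_j$ with $k_{p,1}$. Finally, $\mathbb R\mathrm{Hom}(S_j,S_l)\ne0$ when $C_j$ and $C_l$ meet at a non-stacky point.

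So $HH^0(Q)^\times$ is the product of $k^\times$ and a uniquely divisible group. Choose an isomorphism $\sigma:\Phi\to\Phi^\dagger$, with transpose $\sigma^t$. The only obstruction to a fixed point lies in $H^2(C_2,k^\times)=\{\pm1\}$, and is the residue of $\sigma^{-1}\sigma^t$.

Write $\sigma=\lambda_is_i$ on $k'_i$. Naturality along the ordinary pairs $(i,i+b)$ forces all the $\lambda_i$ to be equal. By 3.3.1 we get $\sigma^t=\sigma$ on each $k'_i$, so the residue is $1$. ∎

Fix such a structure. Let $Y$ be a derived stack, finite over $\mathcal X'$ and supported on $C'$, with bounded structure sheaf. Let $\operatorname{Lift}(Y)$ be the space of lifts to $\mathcal D$ of the functor
$$D^b(Y)\to\mathcal D'\to\mathcal E'\xrightarrow{\Phi}\mathcal E,$$
where the first arrow is pushforward. By Grothendieck duality, $(-)^\vee$ induces a duality on $D^b(Y)$ compatible with pushforward. Hence $C_2$ acts on $\operatorname{Lift}(Y)$, functorially in $Y$. A **self-dual lift** is a homotopy fixed point.

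Call a lift $L$ **admissible** if $LG$ is acyclic whenever $G$ is, and $\omega LG$ is acyclic whenever $\omega'G$ is. Duality exchanges the two conditions. By (3.2) and 3.2.2, an admissible lift sends $k_{p',i}$ to $k_{p,i}$. On the residual gerbe of a stacky point, the space of admissible lifts is contractible.

We will use the following gluing theorem [GR, Chapter 1, §1.4]. The functor $\operatorname{IndCoh}$, with $!$-pullback, takes a pushout of derived schemes along two closed embeddings, one of them nilpotent, to a pullback of categories. By étale descent the same holds for our stacks. Passing to left adjoints, we see that $\operatorname{Lift}$ takes these pushouts to pullbacks.

### 4.2. Obstruction theory

Let $Z$ be the largest pure closed substack of the fibre $V(\mathfrak m\mathcal O_{\mathcal X})$. Since $\mathfrak m\mathcal O_{\mathcal X}$ is globally generated, (T3) gives $\mathbb R\Gamma(\mathcal O_Z)=k$.

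**Proposition 4.2.1.** *Let $Y_0$ be either $Z'$ or the residual gerbe of a stacky point. Let $Y_0\subset Y\subset Y^+$ be nilpotent thickenings inside $\mathcal X'$. Suppose that the ideal $J$ of $Y$ in $Y^+$ is an $\mathcal O_{Y_0}$-module with $H^1(\omega'^{-1}J)=0$. Then every self-dual admissible lift on $Y$ extends to one on $Y^+$.*

*Proof.* Let $L$ be the restriction of the lift to $Y_0$, and fix a stacky point $p'\in Y_0$. For $M\in D^b(Y_0)^{\le0}$, let $Y_0[M]$ be the trivial square-zero extension. By the gluing theorem, the fibre of $\operatorname{Lift}(Y_0[M])\to\operatorname{Lift}(Y_0)$ over $L$ is $\Omega^\infty\mathbb T(M)$, for an exact functor $\mathbb T$ from $D^b(Y_0)$ to rational spectra with $C_2$-action. The same theorem shows that if $M$ is pushed forward from a closed substack $W$, then $\mathbb T(M)$ can be computed on $W$.

We have $Y^+=Y\sqcup_{Y_0[J[1]]}Y_0$. So self-dual extensions are nullhomotopies of a point of $\Omega^\infty\mathbb T(J[1])^{hC_2}$. Any extension is admissible, since by 2.2.1 this can be tested on sheaves on $Y_0$. It therefore suffices to prove that $C_2$ acts by $-1$ on $\pi_0\mathbb T(J[1])$.

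*Step 1: line bundles.* The objects $\mathcal O_{Y_0}$ and $\omega'^{-1}|_{Y_0}$ are exceptional in $D^b(Y_0)$. By admissibility, the functors $\mathbb R\Gamma(L-)$ and $\mathbb R\Gamma(\omega L-)$ kill their respective right orthogonals. Evaluating on $k_{p',0}$ and $k_{p',-1}$, we obtain
$$\mathbb R\Gamma(LG)\simeq\mathbb R\Gamma(G),\qquad\mathbb R\Gamma(\omega LG)\simeq\mathbb R\Gamma(\omega'G),$$
naturally in $G$, with $R$ acting through $k$.

Let $M$ be a shifted line bundle on a closed substack $W\subset Y_0$. The monad of pushforward along $W\to W[M]$ is the tensor algebra on $M^{-1}[-1]$. So extending $L$ to $D^b(W[M])$ amounts to giving a natural transformation $LG\to L(M\otimes G)[1]$. By (3.1) and the Yoneda lemma,
$$\mathbb T(M)\simeq\int_G\mathsf I\big(LG,L(M\otimes G)\big)[1]\simeq\mathbb R\Gamma(\omega'^{-1}M)\otimes(k\otimes_R^{\mathbb L}k)[-2].\tag{4.1}$$
Here the end commutes with tensoring by $k\otimes^{\mathbb L}_Rk$, because that complex is the product of its finite-dimensional shifted cohomology groups and the other factors are bounded.

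*Step 2: reduction to a point.* The simples of $\mathcal A'$ are line bundles on closed substacks. So (4.1) shows that $\mathbb T(M)=0$ whenever $\omega'^{-1}M$ is acyclic. This applies to the cones of
$$H^0(\omega'^{-1}J)\otimes\omega'|_{Y_0}\to J\qquad\text{and}\qquad\omega'|_{Y_0}\to\omega'k_{x'},$$
for any closed point $x'\in Y_0$. Thus $\pi_0\mathbb T(J[1])$ is equivariantly a sum of copies of
$$\pi_0\mathbb T(\omega'k_{x'}[1])\cong\operatorname{Tor}^R_1(k,k),$$
and this representation is independent of $x'$.

Take $x'=p'$. The representation then depends only on the duality-preserving functor $L$ on the residual gerbe. Identify this gerbe with that of $p$, compatibly with the canonical bundles. Then $L$ becomes pushforward to $\mathcal X$.

Its duality-preserving structures are classified by $H^1(C_2,(k^\times)^r)$, for the action $(\lambda_i)\mapsto(\lambda_{-1-i}^{-1})$. This group vanishes because $k$ is algebraically closed. So we may compute the representation in the case where $\mathcal X'=\mathcal X$, $\Phi=\mathrm{id}$, and $L$ is pushforward. In that case $L$ is defined on all of $Z$, so we may replace $p$ by a smooth non-stacky point $x$.

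*Step 3: the sign.* At $x$ we have $\mathbb T(k_x)=\mathsf I(k_x,k_x)[1]$. This maps equivariantly to the deformation complex $\mathbb R\mathrm{End}(k_x)[1]$. Dualising a deformation acts on both by $a\mapsto-a^t$, where transposition is a graded anti-automorphism of $\operatorname{Ext}^*(k_x,k_x)=\Lambda^*T_x$.

A first-order motion of $x$ is self-dual, so the action on $T_x$ is trivial. Hence the action on $\Lambda^qT_x$ is $(-1)^{q+1}$.

By (3.1), transposition exchanges the two factors of $\mathsf I(k_x,k_x)=(k\otimes_R^{\mathbb L}k)[-3]$. So $C_2$ acts there as the flip, up to an overall sign. The map
$$\operatorname{Tor}_0^R(k,k)=H^3\mathsf I(k_x,k_x)\to\Lambda^3T_x$$
is an isomorphism because $x$ is smooth, so this sign is $+1$. The flip acts by $-1$ on $\operatorname{Tor}_1^R(k,k)$, as required. ∎

### 4.3. Lifting near the stacky points

**Lemma 4.3.1.** *For each stacky point $p$, the restriction of $\Phi$ to $\mathcal D'_{p'}$ has an admissible lift. Every such lift is an equivalence $\mathcal D'_{p'}\to\mathcal D_p$.*

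*Proof.* Apply 4.2.1 repeatedly, starting from the residual gerbe. This gives a lift, since $\mathcal D'_{p'}$ is the colimit of the derived categories of its thickenings.

An admissible lift is bijective on simple sheaves. On finite length sheaves it is therefore restriction along a continuous homomorphism
$$\Lambda=\tilde{\mathcal O}\rtimes\mu_r\longrightarrow\Lambda'=\tilde{\mathcal O}'\rtimes\mu_r.$$
We claim that it is injective on $\operatorname{Ext}^1$ between simples. It is enough to show that these groups inject into the morphisms of $\mathcal E'$, which is clear for ordinary pairs.

Let $0\ne v\in\operatorname{Ext}^1(k'_{-1},k'_0)$. By (T2) there is a tangent vector $w\in\operatorname{Ext}^1(k'_0,k'_l)$, independent of $v$, with $l\ne0$. The Yoneda product of two independent tangent vectors is nonzero. Since $(-1,l)$ is ordinary, $wv$ is nonzero in $\mathcal E'$, and hence so is $v$.

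It follows that $\Lambda\to\Lambda'$ is surjective. Both rings are prime orders of dimension three, and a proper quotient of $\Lambda$ has smaller dimension. So the map is an isomorphism. ∎

### 4.4. Lifting over the closed fibre

**Proposition 4.4.1.** *There is a self-dual admissible lift on $Z'$.*

*Proof.* Fix a stacky point $p$. Put
$$\mathcal I=\ker(\mathcal O_Z\to k_p),\qquad N=\mathbb D(\mathcal I)[2],\qquad\Theta=\mathbb D(\mathcal O_Z)[3].$$
Then $\mathcal I$ and $N$ lie in $\mathcal A$, and there is a triangle $N\xrightarrow{\tau}k_p\to\Theta$. The sheaf $\mathcal I$ is the largest pure quotient of $\mathcal H^{-1}(yk_p)$, so $\Phi\mathcal I'\cong\mathcal I$. Self-duality then gives $\Phi N'\cong N$.

*Step 1: reduction to one morphism.* In $D^b(Z')$ we have $\mathbb R\mathrm{Hom}(G,\Theta')=\mathbb R\Gamma(G)^*$. So $\Theta'$ is exceptional, and $D^b(Z')$ is glued from $\Theta'$ and the acyclic complexes along maps out of $\Theta'$.

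By (3.2), a lift which preserves acyclic complexes is thus the same as a lift of the object $\Phi\Theta'$. Those which also send $k_{p'}$ into $\omega^{-1}\mathcal N^b$ correspond to lifts to $\mathcal D$ of the morphism $\Phi\tau':N\to k_p$.

*Step 2: this morphism lifts.* We must show that $\partial(\Phi\tau')\in H^1\mathsf I(N,k_p)$ vanishes. Let $\psi:F\to N$ be any map in $\mathcal D$, with $F$ supported at the stacky points. By 4.3.1 and (3.2), it comes from a map $\psi':F'\to N'$ in $\mathcal D'$. Applying the local lifts to $\tau'\psi'$ shows that $\Phi(\tau')\psi$ lifts to $\mathcal D$. Hence $\psi^*\partial(\Phi\tau')=0$.

Take for $\psi$ the image under $\mathbb D[2]$ of $\mathcal I\to\bigoplus_q\mathcal I/\mathfrak m_q^n\mathcal I$, where $q$ runs over the stacky points. Since $k_{p,-1}$ is acyclic, (T3) gives $\mathbb R\Gamma(\omega^{-1}\mathcal I)=H^0(\omega^{-1}|_Z)$. So $\psi^*$ is obtained by applying $k\otimes_R^{\mathbb L}(-)[-2]$ to
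$$H^0(\omega^{-1}|_Z)\to\bigoplus_qH^0(\omega^{-1}\mathcal I/\mathfrak m_q^n\mathcal I).\tag{4.2}$$

Consider a section which vanishes near every stacky point. By purity it is supported on a union of non-stacky components. By (T4) it gives a section of $\mathcal O_Z$ with the same support, which is zero since $H^0(\mathcal O_Z)=k$.

So (4.2) is injective for $n\gg0$. Both sides are killed by $\mathfrak m$, so it is split injective. Hence $\psi^*$ is injective, and $\partial(\Phi\tau')=0$.

*Step 3: the resulting lifts $L$ are admissible.* As in 4.2.1, we have $\mathbb R\Gamma(LG)\simeq\mathbb R\Gamma(G)$. It remains to check that $\omega LG$ is acyclic when $\omega'G$ is.

Such $G$ are generated by the $k_{q',i}$ with $i\ne-1$, the $S'_j$ with $C'_j$ non-stacky, and the $\mathcal O_{\mathcal C'_j}$ with $C'_j$ stacky. For the acyclic ones among these, the claim follows from 3.2.2. The others are $G=k_{q'}$ and $G=\mathcal O_{\mathcal C'_j}$.

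Let $G_0$ be $k_q$ or $\mathcal O_{\mathcal C_j}$ respectively. By 3.2.2 and 3.2.3 there is an isomorphism $G_0\to LG$ in $\mathcal E$. It lifts to $\mathcal D$ by (3.2), with cone $\mathbb L\pi^*M$ for a perfect complex $M$. Taking cohomology gives $M=\operatorname{cone}(k\to k)$. Since $k$ is not perfect, $M=0$. Thus $LG\cong G_0$, and $\omega G_0$ is acyclic.

*Step 4: self-duality.* The admissible lifts therefore form a torsor under $\Omega^\infty\mathsf I(N,k_p)$. Their components form a finite-dimensional affine space $\mathbb A$, on which $C_2$ acts.

This action is algebraic. To see this, let $B$ be the coordinate ring of $\mathbb A$. Step 1 applies equally to lifts with values in $\mathcal D\otimes\mathbf{per}\,B$. The $B$-linear dual of the universal lift is admissible, as can be checked at closed points, so it is classified by an element of $\mathbb A(B)$.

An algebraic involution of an affine space over $k$ has a fixed point [Se, Theorem 1.2]. The homotopy groups of the corresponding component are vector spaces, so it contains a homotopy fixed point. ∎

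### 4.5. Proof of Theorem B

Consider the chain $Z'\subset V(\mathfrak m')\subset V(\mathfrak m'^2)\subset\cdots$. The first ideal has finite length. Each later ideal $\mathfrak m'^n\mathcal O/\mathfrak m'^{n+1}\mathcal O$ is globally generated, and its largest pure quotient is an $\mathcal O_{Z'}$-module.

So the chain has a refinement in which each ideal $J$ is either a simple skyscraper or a globally generated $\mathcal O_{Z'}$-module. In both cases $H^1(\omega'^{-1}J)=0$, by (T3). Now 4.4.1 and 4.2.1 produce an admissible lift
$$L:\mathcal D'_{C'}\to\mathcal D_C.$$

The category $\mathcal D'_{C'}$ is generated by $\mathcal N'^b$ and $k_{p',0}$. It is also generated by $\omega'^{-1}\mathcal N'^b$ and $k_{p',-1}$. By (3.2), full faithfulness of $L$ therefore reduces to the pair $(k_{p',-1},k_{p',0})$, where it follows from 4.3.1. The image contains generators, so $L$ is an equivalence.

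We next show that $L$ preserves points. Suppose that $Lk_{x'}\cong k_x$ for some $x'\in C'_j$. Then $L\mathcal O_{\mathcal C'_j}\cong\mathcal O_{\mathcal C_j}$ by 3.2.3. For any non-stacky $z'\in C'_j$, the object $Lk_{z'}$ is the cone of a map to $\mathcal O_{\mathcal C_j}$ from a pure sheaf on $C_j$ of generic length one. The map is nonzero, since its cone is indecomposable.

Hence $Lk_{z'}$ is a finite length sheaf. It has a one-dimensional space of sections and is orthogonal to every $k_{q,i}$, so it is a skyscraper $k_z$. Starting from $p'$ and using connectedness, we find that $L$ sends all simple skyscrapers to simple skyscrapers. It does so bijectively, because they form a spanning class.

Simple skyscrapers detect the standard t-structure. So $L$ restricts to an equivalence $\operatorname{coh}_{C'}\mathcal X'\to\operatorname{coh}_C\mathcal X$, which induces a homeomorphism $C'\to C$.

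We finish by Gabriel's reconstruction method [G]. For an affine open $U\subset X$, the quotient of $\operatorname{coh}_C\mathcal X$ by the sheaves supported off $U$ has as its centre the completion of $\mathcal O(U)$ along $C$. So $L$ induces an isomorphism of the formal completions of $X'$ and $X$. Taking global sections gives $R'\cong R$, and Grothendieck's existence theorem gives a compatible isomorphism $X'\cong X$. This lifts to an isomorphism $\gamma$ of canonical stacks.

The autoequivalence $\gamma_*^{-1}L$ of $\operatorname{coh}_{C'}\mathcal X'$ is locally a central Morita equivalence, so it is tensor product with a line bundle. It fixes every $k_{q',i}$ and every $S'_j$. The line bundle therefore has trivial characters and degree zero on each component, and is trivial by (T3). ∎

## 5. Making an equivalence self-dual

### 5.1. The group of autoequivalences

Let $\mathcal G$ be the group of isomorphism classes of t-exact autoequivalences of $\mathcal E$ which fix every simple. Let $E$ be the graded Ext category whose objects are the simples and the $S_j^\sharp$. Let $\operatorname{Out}(E)$ be the group of automorphisms of $E$ fixing all objects, modulo conjugation by scalars on objects.

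**Lemma 5.1.1.** *The group $\mathcal G$ is pro-algebraic, and $\dagger$ is an algebraic involution of it. The group $\operatorname{Out}(E)$ is algebraic, and $\mathcal G\to\operatorname{Out}(E)$ has pro-unipotent kernel.*

*Proof.* Perfect $Q$-modules are limits of their truncations. Inside the left completion of $\mathcal N^b$, they are the objects with finite-dimensional total Ext to each simple. So $\mathcal G$ is also the group of autoequivalences of $\mathcal N^b$ fixing the simples. These fix the $S_j^\sharp$ as well, by §3.3.

Give $E$ its minimal $A_\infty$-structure. Then $\mathcal G$ is the group of $A_\infty$-automorphisms of $E$ fixing all objects, modulo scalar conjugations and homotopy.

We now argue as in Sullivan [Su]. Since $E$ is finite-dimensional in each degree, its $A_\infty$-automorphisms form a pro-algebraic group. Those with trivial linear part form a pro-unipotent subgroup. Integrating a polynomial homotopy shows that the automorphisms homotopic to the identity are the exponentials of boundaries. Boundaries form a closed ideal in the linearly compact Lie algebra of coderivations, so we are dividing by a closed normal subgroup.

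The duality $\mathbb D$ permutes the objects of $E$ up to shift. Thus $\dagger$ is conjugation by an $A_\infty$-anti-isomorphism, and is algebraic. Finally, the maps (3.3) induce isomorphisms on Ext groups in high degrees. So $E$ is finitely generated, and $\operatorname{Out}(E)$ is algebraic. ∎

### 5.2. Proofs of Theorems C and A

*Proof of Theorem C.* Put $g=\Phi^\dagger\Phi^{-1}$. By §3.3 this lies in $\mathcal G$, and $g^\dagger=g^{-1}$. So $\dagger$ acts by inversion on the closure $\Delta$ of the subgroup generated by $g$. Replacing $\Phi$ by $h\Phi$, for $h\in\Delta$, replaces $g$ by $h^{-2}g$.

By 5.1.1, the commutative group $\Delta$ is a product of a pro-unipotent group, a torus and a finite group. The first two factors are divisible. We may therefore assume that the order of $g$ is a power of two.

Suppose that $g\ne1$, and let $c$ be the power of $g$ of order two. Then $c^\dagger=c^{-1}=c$. By Theorem B, $c$ has a lift which acts on sheaves, and hence on their Ext groups, through an automorphism $\gamma$ of $\mathcal X$. We will show that $\gamma$ is unipotent, and deduce that $c=1$.

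Fix a stacky point $p$. Since $\gamma$ fixes each $k_{p,i}$, it lifts to a $\mu_r$-equivariant automorphism $\tilde\gamma$ of $\tilde{\mathcal O}$. Write $T=\bigoplus T_a$, where $T_a=\operatorname{Ext}^1(k_i,k_{i+a})$. By 3.3.1, $g$ acts trivially on these groups for all ordinary pairs, for suitable identifications $gk_i\cong k_i$. The same is then true of $c$. So there are scalars $\lambda_i$ with
$$\tilde\gamma|_{T_a}=\lambda_{i+a}/\lambda_i\qquad\text{whenever }(i,a)\ne(-1,1).\tag{5.1}$$

If $r\ge3$, then (T2) gives a faithful character $b\ne1$ with $T_b\ne0$. By (5.1), the ratio $\lambda_{i+b}/\lambda_i$ is independent of $i$. Hence $\lambda_i=\zeta^i\lambda_0$ with $\zeta^r=1$, and $\tilde\gamma$ acts on $T$ as an element of $\mu_r$.

If $r=2$, then (5.1) says that $\tilde\gamma$ is trivial on $T_0$ and is a scalar $\lambda$ on $T_1$. By (T1) and (T2), the space $\operatorname{Ext}^2(k_1,k_1)$ has dimension at most four. It contains the three-dimensional space $\Lambda^2T_1$ spanned by the elements $vw-wv$, and $\mathbb D$ fixes this subspace pointwise. The same holds at $p'$.

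So $g=\mathbb D\Phi\mathbb D'\Phi^{-1}$ fixes a subspace of codimension at most two, and therefore fixes a nonzero vector of $\Lambda^2T_1$. Since $c$ acts on $\Lambda^2T_1$ by $\lambda^2$, we get $\lambda^2=1$. Again $\tilde\gamma$ acts on $T$ as an element of $\mu_r$.

In both cases we can change $\tilde\gamma$ by a deck transformation so that it is trivial on $T$. Then it acts pro-unipotently on $\tilde{\mathcal O}$. By Chevalley's lemma, $\gamma$ acts pro-unipotently on the complete subring $R$.

By the uniqueness in 2.2.2, $\gamma$ preserves $\mathcal T$. So it induces an automorphism $\alpha$ of $A$ fixing $e$. Let $\alpha=\alpha_s\alpha_u$ be the Jordan decomposition in $\varprojlim\operatorname{Aut}(A/\operatorname{rad}^nA)$. The semisimple part $\alpha_s$ fixes $e$ and is $R$-linear. Since $A=\operatorname{End}_R(Ae)$, it is conjugation by its own restriction to $Ae$, and so is inner.

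Thus $c$ acts on $E$ as the unipotent automorphism $\alpha_u$ does. The objects of $E$ are finite-dimensional $A$-modules, and the stabiliser of their isomorphism classes maps algebraically to $\operatorname{Out}(E)$. So the image of $c$ in $\operatorname{Out}(E)$ is unipotent. By 5.1.1, $c$ itself is unipotent. This is impossible for an element of order two, so $g=1$. ∎

*Proof of Theorem A.* By 3.1.1, a quasi-isomorphism $Q'\simeq Q$ gives a t-exact equivalence. If $X$ is not Gorenstein, then Theorems C and B give compatible isomorphisms $X'\cong X$ and $R'\cong R$. By (T4), this covers every flipping contraction.

If $X$ is Gorenstein, so is $X'$, by 3.2.2. By (T4) both contractions are crepant, so $R$ and $R'$ are isolated compound Du Val singularities. Write $Ae=R\oplus\bigoplus M_j$, where the $M_j$ are indecomposable non-projective maximal Cohen–Macaulay modules. The corner of $Q$ at a primitive idempotent is the derived quotient of some $\operatorname{End}_R(R\oplus M_j)$. By the main theorem of [B2], such a derived quotient determines $R$ among complete local isolated hypersurface singularities of the same dimension. Hence $R\cong R'$. ∎

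**Example 5.2.1.** Theorem A fails for $K$-positive contractions. Contract the zero sections in the total spaces of $\mathcal O(-1)\oplus\mathcal O(-3)$ and $\mathcal O(-2)^{\oplus2}$ over $\mathbb P^1$. In both cases
$$\operatorname{Ext}^*(\mathcal O_C(-1),\mathcal O_C(-1))=k\oplus k^2[-2]\oplus k^3[-3].$$
Every $A_\infty$-operation on the augmentation ideal lands in degree at least four, and so vanishes. The derived contraction algebra is the Koszul dual of this algebra [B1, Appendix A.4], so the two derived contraction algebras are quasi-isomorphic. However, the projectivised tangent cones of the bases are the Hirzebruch surfaces $\mathbb F_2$ and $\mathbb F_0$, so the bases are not isomorphic.
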